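# Binding of heavy atoms in a strong magnetic field and related topics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two atoms of nuclear charge $Z$ in a constant magnetic field with $Z^2\le B\ll Z^3$ bind into a molecule, although Thomas–Fermi theory predicts no binding. The dissociation energy has order $Z^{1/5}B^{14/15}$, up to a logarithm in the upper bound. We also find the asymptotics of the maximal excess negative charge and of the averaged ionization energy, and we estimate the distance between the nuclei. The source of these effects is a boundary layer, which gives the atom a direction-dependent work function.

## 1. Introduction

Ivrii [I] estimated the remainder in the Thomas–Fermi asymptotics of heavy atoms and molecules in a magnetic field, and deduced bounds on their ionization and binding. These effects vanish in Thomas–Fermi theory, so a remainder estimate controls them only from above. Here we determine their size.

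### 1.1. Framework

On $\bigwedge^N L^2(\mathbb R^3,\mathbb C^2)$ let
$$
\mathbf H_N=\sum_{j}\bigl(H_A-V\bigr)_{x_j}+\sum_{j<k}|x_j-x_k|^{-1},\qquad H_A=\bigl((i\nabla-A)\cdot\boldsymbol\sigma\bigr)^2,
$$
with $\nabla\times A=(0,0,B)$. For the atom, $V=Z/|x|$ with $Z$ an integer, and $\mathsf E_N=\inf\operatorname{Spec}\mathbf H_N$. For the molecule, $V=Z/|x|+Z/|x-a|$ and $\widehat{\mathsf E}_N(a)=\inf\operatorname{Spec}\mathbf H_N+Z^2/|a|$.

We write $x=(x',z)$ and $r=|x|$, and $\alpha$ is the angle between $x$ and the $z$-axis. A *field line* is a line $x'=\mathrm{const}$. Put $\beta=B/2\pi$ and $\mathsf D(f,g)=\iint f(x)g(\xi)|x-\xi|^{-1}dx\,d\xi$. Constants $c,C$, including those implied by $\lesssim$ and $\asymp$, do not depend on $Z$ or $B$.

### 1.2. Problems to consider

For the atom we study the *ionization energy* $\mathsf E_{N-1}-\mathsf E_N$ and the *maximal number of electrons*
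$$
N_{\max}=\max\{N:\mathsf E_N<\mathsf E_{N-1}\}.
$$
In the *free nuclei model* we study the distance between the nuclei and the *dissociation energy*
$$
\mathcal D_N=\Sigma_N-\inf_a\widehat{\mathsf E}_N(a),\qquad \Sigma_N=\min_{N_1+N_2=N}(\mathsf E_{N_1}+\mathsf E_{N_2}).
$$
The molecule is bound if $\mathcal D_N>0$.

### 1.3. Density matrix theory

We use the functional of Lieb, Solovej and Yngvason [LSY1],
$$
\mathcal E[\Gamma]=\int\operatorname{Tr}(-\partial_z^2\Gamma_{x'})\,dx'-\int V\rho+\tfrac12\mathsf D(\rho,\rho).
$$
Here $0\le\Gamma_{x'}\le\beta$ are operators on $L^2(\mathbb R)$ and $\rho(x)=\Gamma_{x'}(z,z)$. Let $\mathcal E(N)$ be the infimum under the constraint $\int\rho\le N$.

**Proposition 1.1** ([LSY1, Section IV]). *The infimum is attained, and the minimizing density $\rho\in L^1\cap L^3$ is unique. The function $\mathcal E(N)$ is convex. It has a subgradient $\nu\le0$, equal to $0$ if $\int\rho<N$, with the following property. Put $\phi=V-\rho*|x|^{-1}$, $u=\phi+\nu$ and $H=-\partial_z^2-u(x',\cdot)$. Then for almost every $x'$*
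$$
1_{H<0}\le\beta^{-1}\Gamma_{x'}\le1_{H\le0}.\tag{1.1}
$$

The proof uses the direct method and linearization, and is the same for one or two nuclei (see also [N]). Applied to $\mathcal E[\Gamma]-\nu\int\rho$, it shows that every $\nu<0$ occurs for some $N$.

Put $T(u)=\beta\int\operatorname{Tr}(-\partial_z^2-u)_-\,dx'\ge0$. Since $\frac12\mathsf D(\rho,\rho)\ge\int\psi\rho-\frac1{8\pi}\|\nabla\psi\|^2$, for all $\psi\in\dot H^1$ and $\nu\le0$ we have
$$
\mathcal E(N)\ge\nu N-T(V-\psi+\nu)-\tfrac1{8\pi}\|\nabla\psi\|^2.\tag{1.2}
$$
Equality holds for $\psi=V-\phi$ and the $\nu$ of Proposition 1.1.

### 1.4. Main results sketched and plan of the paper

Our main result (Theorem 6.1) is that, for some $\epsilon>0$ and all $Z^2\le B\le\epsilon Z^3$,
$$
c\,Z^{1/5}B^{14/15}\le\mathcal D_{2Z}\le C\,Z^{1/5}B^{14/15}\log(Z^3/B).
$$

The reason is that, seen from outside, the atom is a conducting ball. Its radius is the Thomas–Fermi radius $\bar r\asymp Z^{1/5}B^{-2/5}$, and its work function is $\kappa_0\beta^{2/3}|\cos\alpha|^{4/3}$. The universal constant $\kappa_0>0$ is defined by a one-dimensional problem. Since the work function is not constant, the neutral atom has a quadrupole moment, and two suitably placed atoms attract each other.

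The mean work function and the corresponding charge are
$$
\mathsf I=\kappa\beta^{2/3},\qquad Q=\mathsf I\,\bar r\asymp Z^{1/5}B^{4/15},\qquad\text{where }\kappa=\tfrac37\kappa_0.\tag{1.3}
$$
As $B/Z^3\to0$ with $B\ge Z^2$, the ionization energy, averaged over many electrons, is asymptotic to $\mathsf I$ (Theorem 4.2). In the same limit $N_{\max}-Z$ is asymptotic to $Q$ (Theorem 5.1).

Section 2 locates the boundary of the atom in density matrix theory, and Section 3 analyzes the boundary layer. Section 4 passes to the many-body energy. Sections 5 and 6 treat negative ions and molecules. The one-dimensional estimates used throughout are in Appendix A.

## 2. Comparison with Thomas–Fermi theory

### 2.1. Rescaling

In Sections 2 and 3 we consider the atom. We measure length, charge, potential and energy in the units $\beta^{-1/3}$, $\beta^{1/3}$, $\beta^{2/3}$ and $\beta$. This replaces $\beta$ by $1$ and $Z$ by $\zeta=Z\beta^{-1/3}$. Then
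$$
\Delta u=4\pi\rho-4\pi\zeta\delta_0,
$$
$u-\zeta/r$ is continuous, and $u\to\nu$ at infinity. By uniqueness, $u$ is axially symmetric and even in $z$.

The Thomas–Fermi potential $U$ is the radial solution of $\Delta U=4\sqrt U-4\pi\zeta\delta_0$ that is positive for $r<R$ and zero for $r\ge R$ (see [LSY2]). By scaling, $\zeta=\mathrm{const}\cdot R^5$. In the original units
$$
\bar r=\beta^{-1/3}R,\qquad R\asymp(Z^3/B)^{1/15}.
$$

Put $d=(R-r)_+$, $s=(r-R)_+$, $y=\sqrt U$ and $g=\max(1,R/r)^{5/2}$. The function $\chi=rU$ solves $\chi''=4\sqrt{r\chi}$ with $\chi(R)=\chi'(R)=0$. Multiplying by $\chi'$ and integrating gives $U=\frac19d^4(1+O(d/R))$ for $r\ge R/2$. For $0<r<R$ it gives
$$
y\asymp d^2(R/r)^{1/2},\quad -\partial_rU\asymp\frac{RU}{rd},\quad \frac{|\nabla y|^2}{y}\asymp g,\quad \Delta y=2-\frac{|\nabla y|^2}{y}.\tag{2.1}
$$

### 2.2. Location of the boundary

Fix $M>0$. From now on $-M\le\nu\le0$ and $R$ is large, and constants may depend on $M$. We use Harnack's inequality in the following form: if $f\ge0$ in $B(x_0,2L)$ and $f(x_0)=0$, then $f\lesssim L^2\sup|\Delta f|$ in $B(x_0,L)$.

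**Proposition 2.1.** *We have $|u-U|\le C(1+y)$ everywhere, and $u\le C(1+s)^{-2}$ for $r\ge R$.*

*Proof. Step 1: upper barrier.* For $A\ge1$ put $b=(y+A)^2$. By (2.1),
$$
4\sqrt b-\Delta b\asymp Ag\qquad(x\ne0).\tag{2.2}
$$
Since $u-U$ is bounded, $u\le b$ for large $A$. Take the least such $A\ge1$, and suppose it is large. The difference $u-b$ tends to $-\infty$ at $0$ and is negative at infinity, so it vanishes at some $x_0\ne0$.

Let $k=y+A$ and $L=c_1\min(r,d+\sqrt A)$, evaluated at $x_0$, with $c_1$ small. In $B(x_0,4L)$, (2.1) gives
$$
b=k^2(1+O(c_1)),\qquad L^2(k+L^{-1}+Ag)\lesssim c_1k^2.
$$
Lemma A.1 gives $\rho\lesssim k+L^{-1}$. Harnack's inequality for $b-u$ then gives $u\asymp k^2$ in a smaller ball of comparable radius, where also $|\Delta u|\lesssim k^2/L^2$. By interior elliptic estimates, $u$ is $(k,L)$-regular on the field lines near $x_0$, in the sense of Appendix A.2. Lemma A.4 yields
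$$
|4\pi\rho-4\sqrt u|\lesssim(k/L^2)^{1/3}+L^{-1}\lesssim A^{1/3}g.
$$
Together with (2.2), this gives $\Delta(u-b)>0$ near $x_0$ if $A$ is large. That is impossible at a maximum. Hence $A\le C$, and Lemma A.1 gives $\rho\lesssim1+y+1/r$.

*Step 2: external zone.* Let $m(t)=\sup_{s\ge t}u_+$, which is bounded by Step 1. It suffices to prove that $m(2t)\le\max(C_1t^{-2},m(t)/8)$ for large $t$.

Suppose this fails. Then there is $x_0$ with $s\ge2t$ such that $m_0=u(x_0)\ge C_1t^{-2}$ and $u\le8m_0$ in $B(x_0,t)$. Green's formula in this ball gives $\int_{B(x_0,t/2)}\rho\lesssim m_0t$.

Let $f$ be a standard radial bump in $B(x_0,t/8)$. Since $u$ is subharmonic, $\int(uf^2-|\partial_zf|^2)\gtrsim m_0t^3$ if $C_1$ is large. Let $\chi$ be a standard cutoff in $B(x_0,t/2)$, equal to $1$ on the support of $f$. On each field line, (1.1) and (A.1) give
$$
-\langle f,Hf\rangle\le\|f\|^2\sum_{\lambda_j<0}|\lambda_j|\,\|\chi\psi_j\|^2\lesssim t\,m_0\int_{\operatorname{supp}\chi}\rho\,dz.
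$$
Integrating over the lines, we get $m_0t^3\lesssim m_0^2t^2$, so $t\lesssim m_0\le C$. This proves the claim.

By Lemma A.1 we now have $\rho\lesssim(1+s)^{-1}$ for $r\ge R-2$.

*Step 3: lower barrier.* Given a constant $C_2$, choose a bounded radial function $\theta$ such that
$$
y+\Delta\theta\ge c(1+s)^{-4}\ \text{ everywhere},\qquad y+\Delta\theta\ge C_2/r\ \text{ for }r\le1.\tag{2.3}
$$
We take $\theta=c'(R/r)(r-R+3)^{-1}$ for $r\ge R-1$, with $c'$ small, and $\theta=C_2r$ for $r\le1$. Both pieces are cut off smoothly within unit distance.

Put $b=F_A(y)+\theta-4A^2$, where
$$
F_A(y)=\tfrac12y^2\quad(y\le2A),\qquad F_A(y)=(y-A)^2+A^2\quad(y\ge2A).
$$
This family decreases in $A$. By (2.1),
$$
\Delta b=2y+\Delta\theta\quad(y<2A),\qquad \Delta b\ge4(y-A)+cAg+\Delta\theta\quad(y>2A).
$$
As before, take the least $A\ge1+\sqrt M$ with $u\ge b$, and suppose it is large. Then $u=b$ at some $x_0\ne0$. We show that $\Delta(u-b)<0$ near $x_0$, which is impossible at a minimum.

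(a) Let $y(x_0)>2A$. Put $k=y-A$ and $L=c_1\min(r,d)$ at $x_0$. By Step 1 and Harnack's inequality, $u-u(x_0)=O(c_1k^2)$ in $B(x_0,L)$. The constant $E=k^2-u(x_0)$ is positive, and $u+E$ is $(k,L)$-regular. The spectral function increases with the energy, so Lemma A.4 for $u+E$ gives $4\pi\rho\le4k+Cg$ near $x_0$. (If $kL\lesssim1$, use Lemma A.1 instead.) For large $A$ this is less than $\Delta b$.

(b) Let $y(x_0)\le2A$, so that $u(x_0)\le-2A^2+C$. Put $L=c_1\min(r,d)$ if $r<R-1$, and $L=c_1(1+s)^{1/2}$ otherwise. The bounds on $\rho$ from Steps 1 and 2, with Harnack's inequality, give $u\le-A^2$ in $B(x_0,L)$. By Lemma A.1(ii), $\rho\lesssim L^{-1}e^{-cAL}$ near $x_0$. Choose first $C_2$ and then $A$ large. Then (2.3) gives $4\pi\rho<2y+\Delta\theta\le\Delta b$.

Thus $A\le C$, and $u\ge U-C(1+y)$. ∎

**Corollary 2.2.**

*(i) For $r\ge\epsilon R$ and $d\ge C_\epsilon$, the function $u$ is $(d^2,d)$-regular on field lines, and $|\nabla(u-U)|\le C_\epsilon d$.*

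*(ii) For each $\delta>0$, we have $\rho\le C_\delta(1+s)^{-5}$ on $\{r\ge R,\ u\le-\delta\}$.*

*Proof.* (i) Regularity follows from $u\asymp d^4$ and $|\Delta u|\lesssim d^2$. Lemma A.4 then gives $|\Delta(u-U)|\lesssim1$, while $|u-U|\lesssim d^2$. The gradient bound follows.

(ii) From $|u|\lesssim1$ and $\rho\lesssim(1+s)^{-1}$ we get $|\nabla u|\lesssim(1+s)^{-1/2}$. Apply Lemma A.1(ii) with $L=c\delta(1+s)^{1/2}$. ∎

## 3. Analysis in the boundary strip

### 3.1. Heuristics

At depth $d$ the semiclassical parameter is $d^{-3}$, so the strip $d\lesssim1$ is fully quantum. A wave entering the atom along a field line returns with a phase of order $R^3$, and this phase varies rapidly from line to line. On average, therefore, the interior absorbs the wave. The resulting problem in the strip sees only the angle $\alpha$, which scales out. We now prove this.

### 3.2. Density on an infinite field line

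Let $\mathcal U$ be the class of real functions $u\in C^1(\mathbb R)$ that are bounded on $[-K_0,\infty)$ and $(z^2,|z|)$-regular for $z\le-K_0$. The constants are fixed, and $K_0$ is large.

For $K\ge K_0$ put $u^K(z)=u(\max(z,-K))$. Let $G^K$ be the diagonal Green function of $-\partial_z^2-u^K$, and let $\rho^K$ be its spectral function at energy $0$.

**Proposition 3.1.** *For $u\in\mathcal U$, the limit $\rho[u]=\lim_{K\to\infty}\rho^K$ exists pointwise. It has the following properties.*

*(i) It is continuous under locally uniform convergence in $\mathcal U$.*

*(ii) As $z\to-\infty$, there is $\Theta=O(|z|^{-3})$ such that*
$$
\rho[u]-\sqrt u/\pi=O(|z|^{-1}),\qquad \rho[u]-\sqrt u/\pi=\Theta'+O(|z|^{-3}).
$$

*(iii) Let $u_1,u_2\in\mathcal U$, with $u_1-u_2=O(|z|^{-1})$ as $z\to-\infty$. Let $\vartheta$ be Lipschitz, equal to $0$ for $z\le0$ and to $\pi/2$ for large $z$. Then*
$$
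\int\cos^2\vartheta\,(u_1-u_2)(\rho[u_1]-\rho[u_2])\,dz\ge-\int\vartheta'^2(\rho[u_1]+\rho[u_2])\,dz.\tag{3.1}
$$

*Proof.* We use the notation of Appendix A.2, with $d=|z|$. Patch the mollifications of $u$ by a dyadic partition of unity. Then $|\tilde u-u|+|\varepsilon|\lesssim d^{-5/4}$ and $|q|\asymp(d^4+\tau)^{1/2}$.

For $u^K$ we have $w_-(-K)=O(K^{-3})$. Apply Lemma A.2 to $w_-$ starting from $-K$, and to $w_+$ starting from $z/2$. For $2K_0\le d\le K$ this gives
$$
|w_-|\lesssim K^{-3}+\frac{d^{-5/4}}{d+\tau},\qquad |w_+|\lesssim e^{-c\tau d/|q|}+\frac{d^{-5/4}}{d+\tau}.\tag{3.2}
$$

Fix $z$ and $\tau$. Let $\Phi_K(w)$ be the value of $(m_-+m_+)^{-1}$ at $z$ when $m_-$ is generated by the condition $w_-(-K)=w$. This condition gives $\operatorname{Im}m_-(-K)\le0$ whenever
$$
|w|\le1-C(K^{-3}+\tau K^{-4}).\tag{3.3}
$$
By (A.2), $\Phi_K$ is holomorphic on this disc and bounded by $|\operatorname{Im}m_+(z)|^{-1}$, which does not depend on $K$. By (3.2), $G^{K'}=\Phi_K(0)+O(K^{-9/4})$ for all $K'\ge K$. Hence $G=\lim G^K$ exists, uniformly on $\mathcal U$.

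For $\tau\le1$, the value $m_-(-2K_0)$ is close to $q$. It is therefore bounded, with imaginary part at most $-c$. By (A.2), $G^K$ and $G$ are bounded as $\tau\to0$, locally uniformly in $z$. Lemma A.3 now proves that $\rho[u]$ exists and that
$$
\rho[u]=\frac{\sqrt{u_+}}\pi-\frac1\pi\int_0^\infty\operatorname{Re}(G-G_0)\,d\tau.\tag{3.4}
$$
Each $G^K$ depends continuously on $u$, so (i) follows.

(ii) By (A.3), $G^K=(1+w_+)/2q+O(|w_-|/|q|)$. Thus (3.2) and (3.4) give
$$
\rho[u]-\frac{\sqrt u}\pi=-\frac1{2\pi}\int_0^\infty\operatorname{Re}\frac{w_+}q\,d\tau+O(d^{-3}),
$$
and the integral is $O(d^{-1})$. The differential equation for $w_+$ gives
$$
\frac{w_+}q=\Bigl(\frac{w_+}{2q^2}\Bigr)'+O\Bigl(\frac{|w_+|}{d|q|^2}+\frac{|\varepsilon|}{|q|^3}\Bigr).
$$
So we may take $\Theta=-\frac1{4\pi}\int_0^\infty\operatorname{Re}(w_+/q^2)\,d\tau$.

(iii) First work on a finite interval with Dirichlet conditions, and let $\gamma_j=1_{H_j<0}$. The operator
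$$
\gamma=\cos\vartheta\,\gamma_2\cos\vartheta+\sin\vartheta\,\gamma_1\sin\vartheta
$$
satisfies $0\le\gamma\le1$, so $\operatorname{Tr}H_1\gamma\ge\operatorname{Tr}H_1\gamma_1$. By the IMS localization formula,
$$
\operatorname{Tr}H_1\cos\vartheta\,(\gamma_2-\gamma_1)\cos\vartheta\ge-\int\vartheta'^2\rho_1.
$$
Adding the same inequality with $1$ and $2$ exchanged gives (3.1) on the interval.

If $u_1=u_2$ near $-\infty$, apply this to $u_j^K$. Let the interval expand, and then let $K\to\infty$. Lemmas A.1 and A.3 justify both limits.

In general, replace $u_2$ by $u_1+\chi(z/n)(u_2-u_1)$, with a smooth cutoff $\chi$ equal to $1$ on $[-1,\infty)$, and let $n\to\infty$. The integrands converge by (i). By (ii) they are $O(z^{-2})$ at $-\infty$, uniformly in $n$. ∎

### 3.3. Averaging over the field lines

Fix $0<\alpha<\pi/2$. In the plane of $(x_1,z)$, put $s=x_1\sin\alpha+z\cos\alpha$ and $d=(-s)_+$. An *edge solution* is a function $u\in C^1(\mathbb R^2)$ whose restrictions to the field lines, with origin at $s=0$, lie in $\mathcal U$, and which satisfies
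$$
\Delta u=4\pi\rho[u],\qquad |u-d^4/9|\lesssim1+d^2,\qquad u\lesssim s^{-2}\ \text{ for }s\ge1.\tag{3.5}
$$
Here $\rho[u]$ is computed on each field line.

**Proposition 3.2.** *Let $R\to\infty$ and $x_R=R(\sin\alpha,0,\cos\alpha)$. Along a subsequence, $u(x_R+\cdot)$ converges in $C^1_{\rm loc}$ to an edge solution.*

*Proof.* Compactness and the bounds follow from Section 2. By axial symmetry, the limit does not depend on $x_2$. It remains to identify the weak limit of $\rho$.

Fix $\tau>0$, a height $z$ and a short interval $J$ of values of $x_1$, both relative to $x_R$. Let $G_R$ be the diagonal Green function on the line $x_1\in J$, $x_2=0$. By Lemma A.3 and (3.4), it suffices to prove that $\int_JG_R\,dx_1\to\int_JG\,dx_1$.

Since $u$ is even, $G_R$ is the mean of the Neumann and Dirichlet Green functions of the half-line starting at the equatorial plane. Let $z_K$ be the height at distance $K$ below $x_R$. By Corollary 2.2, Lemma A.2 applies on all of $[0,z_K]$. Choose the mollification even in $z$, and by a rule independent of $x_1\in J$. Then $w_-(0)=\pm1$ in the two cases, and
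$$
w_-(z_K)=\pm e^{-2S}+O(K^{-9/4}),\qquad S(x_1)=\int_0^{z_K}q\,dz,\qquad\operatorname{Re}S\ge c\tau/K.
$$
For large $K$, both $w_-(z_K)$ and $\pm e^{-2S}$ lie at distance $\gtrsim\tau/K$ from the boundary of the disc (3.3). Cauchy's estimate shows that each half-line Green function equals $\Phi_K(\pm e^{-2S})+O(K^{-5/4})$, with a constant depending on $\tau$.

Along these lines, $\partial_1U\asymp-d^3$ and $\partial_1(u-U)=O(d)$. Therefore, uniformly on $J$,
$$
S'=-\int_0^{z_K}\frac{\partial_1\tilde u}{2q}\,dz=i\lambda_R(1+o(1)),
$$
where $\lambda_R\asymp R^2$ is real and independent of $x_1$. For each $j\ge1$ and each subinterval $J'\subset J$, it follows that
$$
\int_{J'}e^{-2jS}dx_1=\frac1{i\lambda_R}\int_{J'}e^{-2jS}S'\,dx_1+o(1)\to0.
$$

The potentials converge locally uniformly and are bounded in the external zone. Hence $m_+$ and the Taylor coefficients of $\Phi_K$ converge uniformly on $J$ to continuous functions. Only the constant term $\Phi_K(0)$ survives integration over $J$. Since $\Phi_K(0)\to G$ as $K\to\infty$, the claim follows. ∎

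### 3.4. The boundary layer equation

**Proposition 3.3.** *For each $\alpha$ the edge solution is unique. It equals*
$$
(\cos\alpha)^{4/3}\,Y\bigl((\cos\alpha)^{-1/3}s\bigr),\tag{3.6}
$$
*where $Y$ does not depend on $\alpha$, and*
$$
Y''=4\pi\rho[Y],\qquad Y=z^4/9+O(|z|^{-1})\ \text{ as }z\to-\infty,\qquad Y\text{ is bounded as }z\to+\infty.
$$

*Proof. Step 1: decay.* Let $u$ be an edge solution and $v=u-d^4/9$. Suppose that $|v|\lesssim d^p$ for large $d$, where $0\le p\le2$. By Proposition 3.1(ii),
$$
\Delta v-6v/d^2=4\pi\partial_z\Theta+O(d^{p-3}).
$$
The average $\bar v=\int_0^1v(x_1,z+t)\,dt$ therefore satisfies $\Delta\bar v-6\bar v/d^2=O(d^{p-3})$.

We have $(\Delta-6d^{-2})d^\mu=(\mu-3)(\mu+2)d^{\mu-2}$. Apply the maximum principle in strips, with the supersolution $Cd^{p-1}+\delta d^{5/2}$, and let $\delta\to0$. This gives $|\bar v|\lesssim d^{p-1}$.

On a disc of radius $d/2$, split $v=v_1+v_2$, where $\Delta v_1=4\pi\partial_z\Theta$ with zero boundary values. Then $|v_1|\lesssim d^{-2}$, and $|\nabla v_2|\lesssim d^{p-1}$ on the concentric disc of half the radius. Hence $|v-\bar v|\lesssim d^{p-1}$.

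Taking $p=2,1,0$ in turn, we obtain $v=O(d^{-1})$.

*Step 2: uniqueness.* Now let $v=u_1-u_2$ be the difference of two edge solutions. It is bounded, and it is $O(d^{-1})$ for large $d$. Put
$$
\vartheta(t)=\tfrac\pi2\min\bigl(1,(|t|-1)_+\bigr),\qquad\chi=\cos\vartheta(x_1/L)\,\cos\vartheta(s_+/L).
$$
Then $\int v^2|\nabla\chi|^2\le C$. By Lemma A.1, $\rho[u_j]\lesssim1/s$ for $s\ge1$. Integrating (3.1) over the lines therefore gives
$$
\int\chi^2v\,(\rho[u_1]-\rho[u_2])\ge-C/L.
$$
Multiply the equation for $v$ by $\chi^2v$ and integrate by parts. There is no contribution from $z=-\infty$, since $v=O(d^{-1})$ and $\nabla v$ is bounded. We obtain
$$
\|\chi\nabla v\|^2\le C/L+C\|\chi\nabla v\|_{L^2(\operatorname{supp}\nabla\chi)}.
$$
This shows first that $\nabla v\in L^2$. Letting $L\to\infty$ again, we get $\nabla v=0$. Hence $v=0$.

*Step 3: scaling.* Translations parallel to $\{s=0\}$ preserve edge solutions, so the unique edge solution depends only on $s$. Write it in the form (3.6). Since $\rho[\lambda^2Y(\lambda\,\cdot)]=\lambda\rho[Y](\lambda\,\cdot)$, equation (3.5) becomes the stated equation for $Y$. Conversely, this $Y$ defines through (3.6) an edge solution at every other angle. ∎

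The function $Y$ is convex and bounded at $+\infty$, so it is nonincreasing. We define
$$
\kappa_0=-\lim_{z\to+\infty}Y(z).
$$

**Proposition 3.4.** $\kappa_0>0$.

*Proof.* We have $Y\lesssim z^{-2}$ for $z\ge1$, so $\kappa_0\ge0$. Also $\int_0^\infty z\,Y''\,dz=Y(0)+\kappa_0<\infty$. Suppose that $\kappa_0=0$, so that $Y\ge0$.

Let $t$ be large and $\eta=t^{-2}$. Let $\operatorname{Im}\lambda>0$ and $|\lambda|\le2\eta$, and let $f$ be the solution of $-f''-Yf=\lambda f$ that is square integrable at $+\infty$. Normalize it by $|f|^2+|f'|^2=1$ at $z_0=-2K_0$.

Since $Y'\le0$, the function $P=|f|^2+|f'|^2/(Y+\eta)$ satisfies $P'\ge-3\sqrt\eta\,P$. Hence $P\ge c$ on $[t,2t]$. On this interval $0\le Y\lesssim t^{-2}$. Rescaling the equation to the unit interval gives $\int_t^{2t}|f|^2\ge ct$.

As in Section 3.2, $m_-(z_0)$ is bounded and has imaginary part at most $-c$, uniformly in $\lambda$ and $K$. By (A.2), the Green function of $-\partial_z^2-Y^K$ satisfies, for $z\ge z_0$,
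$$
\operatorname{Im}G^K(z,z;\lambda)\ge|G^K(z_0,z;\lambda)|^2\,|\operatorname{Im}m_-(z_0)|\ge c|f(z)|^2.
$$
Integrate over $z\in[t,2t]$ and $\operatorname{Re}\lambda\in[-\eta,0]$. Let $\operatorname{Im}\lambda\to0$, and then $K\to\infty$. This gives $\int_t^{2t}\rho[Y]\ge ct\eta=c/t$ for all large $t$, which contradicts $\int_0^\infty zY''\,dz<\infty$. ∎

### 3.5. The external zone

Let $\mathcal H_\nu$ be harmonic for $|x|>1$, with boundary values $-\kappa_0|\cos\alpha|^{4/3}$ and limit $\nu$ at infinity. The mean of these boundary values is $-\kappa$, with $\kappa$ as in (1.3).

**Theorem 3.5.** *As $R\to\infty$, uniformly in $\nu\in[-M,0]$, the following hold.*

*(i) $u(Rx)-\mathcal H_\nu(x)\to0$ uniformly for $|x|\ge1+\epsilon$, for every $\epsilon>0$.*

*(ii) $u\le-cR/r$ for $r\ge2R$. Moreover, $\rho=0$ for $|x'|\ge2R$, and $\rho\lesssim e^{-c\sqrt{Rr}}$ for $r\ge3R$.*

*(iii) $\int\rho=\zeta+(\kappa+\nu+o(1))R$.*

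*Proof.* On the sphere $r=R+K$, the function $u$ is bounded. By Propositions 3.2 and 3.3 it converges, for almost every direction, to $|\cos\alpha|^{4/3}Y(K|\cos\alpha|^{-1/3})$. As $K\to\infty$, this tends to $-\kappa_0|\cos\alpha|^{4/3}$.

For $r>R+K$, the subharmonic function $u$ lies below the harmonic function $h^+$ that has the same values on this sphere and at infinity.

For a lower bound, let $h^-$ be harmonic, with values $\min(u,-\delta)$ on the sphere and $\min(\nu,-\delta)$ at infinity. Put $\theta=C_\delta(R/r)(1+r-R)^{-2}$, with $C_\delta$ large. Wherever $u<h^-+\theta-\theta(R+K)$, we have $u<-\delta$, and so $\Delta u\le\Delta\theta$ by Corollary 2.2(ii). By the minimum principle this set is empty. Hence $u\ge h^--C_\delta K^{-2}$.

Letting $R\to\infty$, then $K\to\infty$, and finally $\delta\to0$ proves (i).

For $r\ge2R$, the exterior Poisson kernel is comparable to $R/r$ times the normalized surface measure. For fixed large $K$, the boundary data of $h^+$ are at most $CK^{-2}$, and their mean is at most $-\kappa/2$. Since $\nu\le0$, we get $u\le h^+\le-cR/r$. The rest of (ii) follows from (1.1) and Lemma A.1(ii).

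By Newton's theorem and (ii), the mean of $u$ over $r=3R$ is $\nu+(\zeta-\int\rho)/3R+o(1)$. By (i), it is also $\nu-(\kappa+\nu)/3+o(1)$. This proves (iii). ∎

## 4. Ground state energy

We return to the original units and allow one or two nuclei, in any position. Assume that $B\ge Z^2$ and $N\le CZ$. Let $\Gamma,\rho,\nu,u$ be as in Proposition 1.1.

Put $\ell=B^{-1/2}$, let $r_m$ be the distance to the $m$-th nucleus, and define
$$
\Lambda=\sum_m\frac{Z}{r_m(1+Br_m^2)}.
$$
Since $u\le V$, Lemma A.1 gives
$$
\rho\lesssim B\sum_m\bigl((Z/r_m)^{1/2}+r_m^{-1}\bigr),\qquad\int\Lambda\rho\lesssim Z^{3/2}B^{1/4}+ZB^{1/2}\lesssim ZB^{1/2}.\tag{4.1}
$$
The same bounds hold for the density associated by (1.1) with any potential not exceeding $CV$.

Let $\Pi$ be the projection onto the lowest Landau band. Its transverse kernel has modulus $\beta e^{-B|x'-\xi'|^2/4}$. We have $\Pi=\beta\int|f_{x'}\rangle\langle f_{x'}|\,dx'$, where $f_{x'}$ are the normalized Gaussian coherent states.

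### 4.1. Lower estimate

Let $\chi_\ell$ be the uniform probability density on $B(0,\ell)$. Put
$$
\varrho=\sum_j\chi_\ell(\cdot-x_j),\qquad X=\mathsf D(\varrho-\rho,\varrho-\rho),\qquad\psi_\ell=\chi_\ell*\rho*|x|^{-1}.
$$
Newton's theorem gives $\sum_{j<k}|x_j-x_k|^{-1}\ge\frac12\mathsf D(\varrho,\varrho)-CN/\ell$. With $W=V-\psi_\ell+\nu$, it follows that
$$
\mathbf H_N\ge\sum_j(H_A-W)_{x_j}+\nu N-\tfrac12\mathsf D(\rho,\rho)+\tfrac12X-CZB^{1/2}.\tag{4.2}
$$
By (4.1), $W\le u+CB^{1/2}$ and $\chi_\ell*\rho\lesssim B^{3/2}$. Hence
$$
|\nabla\psi_\ell|\lesssim\|\chi_\ell*\rho\|_\infty^{2/3}N^{1/3}\lesssim BZ^{1/3}.
$$

Split $W=W_1+V_1$, where $V_1=V-\sum_mZ(r_m^2+\ell^2)^{-1/2}$, so that $0\le V_1\lesssim\Lambda$. For a one-particle state $f$, put $f_0=\Pi f$ and $f_1=f-f_0$. Then
$$
2|\langle f_1,V_1f_0\rangle|\le\langle f_0,V_1f_0\rangle+\langle f_1,V_1f_1\rangle.
$$
Also $(1-\Pi)W_1f_0=[W_1,\Pi]f_0$. The Cauchy–Schwarz inequality for the kernel of this commutator gives
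$$
\|[W_1,\Pi]f_0\|^2\lesssim\ell^2\int\Bigl(\sum_m\frac{Z^2}{(r_m+\ell)^4}+B^2Z^{2/3}\Bigr)|f_0|^2\lesssim B\int(\Lambda+B^{1/2})|f_0|^2.
$$
Using $2|\langle f_1,W_1f_0\rangle|\le B\|f_1\|^2+B^{-1}\|[W_1,\Pi]f_0\|^2$, we obtain
$$
H_A-W\ge\Pi(-\partial_z^2-u-C\Lambda)\Pi+(1-\Pi)(H_A-B-2V)(1-\Pi)-CB^{1/2}.
$$

Now take the trace against the one-particle density matrix $\gamma$ of a fermionic state. The operators $\beta\langle f_{x'},\gamma f_{x'}\rangle$ on $L^2(\mathbb R)$ lie between $0$ and $\beta$, and their density is that of $\Pi\gamma\Pi$. So the first term contributes at least $-T(u+C\Lambda)$. By the variational principle on each line and (4.1), this is at least $-T(u)-CZB^{1/2}$.

On the range of $1-\Pi$ we have $H_A\ge2B$, and so $H_A-B\ge\frac14((i\nabla-A)^2+B)$. The Lieb–Thirring inequality $\operatorname{Tr}((i\nabla-A)^2-F)_-\lesssim\int F_+^{5/2}$ [LT] shows that the second term contributes at least
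$$
-C\int(8V-B)_+^{5/2}\ge-CZ^3B^{-1/2}\ge-CZB^{1/2}.
$$

By (4.2) and the case of equality in (1.2),
$$
\mathbf H_N\ge\mathcal E(N)+\tfrac12X-CZB^{1/2}.\tag{4.3}
$$

### 4.2. Upper estimate

Lieb's variational principle [L1] states that, if $0\le\gamma\le1$ and $\operatorname{Tr}\gamma=N$, then
$$
\inf\operatorname{Spec}\mathbf H_N\le\operatorname{Tr}\gamma(H_A-V)+\tfrac12\mathsf D(\rho_\gamma,\rho_\gamma).
$$
Take $\gamma=\int|f_{x'}\rangle\langle f_{x'}|\otimes\Gamma_{x'}\,dx'\le\Pi$. If $\int\rho<N$, place the remaining mass far away, at arbitrarily small cost.

The kinetic energy of $\gamma$ equals that of $\Gamma$. Its density is $\rho$ convolved in $x'$ with a centered Gaussian of width $\ell$. This convolution does not increase $\mathsf D$. By Taylor's formula, it lowers $V$ by at most $C\Lambda$. So (4.1) gives the upper bound $\mathcal E(N)+CZB^{1/2}$.

### 4.3. Summary

We have proved the following.

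**Proposition 4.1.** *For $B\ge Z^2$ and $N\le CZ$, uniformly in the positions of the nuclei,*
$$
\inf\operatorname{Spec}\mathbf H_N=\mathcal E(N)+O(ZB^{1/2}).
$$
*Every ground state satisfies $\langle X\rangle\lesssim ZB^{1/2}$.*

This error is smaller than the effects of the boundary layer, because
$$
ZB^{1/2}\le B\asymp R^{-1}\,\bar rB^{4/3},\qquad\bar rB^{4/3}\asymp Q^2/\bar r\asymp Z^{1/5}B^{14/15}.\tag{4.4}
$$

For the atom, Theorem 3.5(iii) and the monotonicity of $\nu$ in $N$ give, for $N\ge Z-CQ$,
$$
\nu=\min\bigl(0,\,-\mathsf I+(N-Z)/\bar r\bigr)+o(\mathsf I).\tag{4.5}
$$
Integrating this in $N$ and applying Proposition 4.1, we obtain:

**Theorem 4.2.** *Let $B\ge Z^2$ and $B/Z^3\to0$. Then, uniformly for $Z-CQ\le N\le Z+Q$,*
$$
\mathsf E_N-\mathsf E_Z=-\mathsf I\,(N-Z)+\frac{(N-Z)^2}{2\bar r}+o\bigl(Z^{1/5}B^{14/15}\bigr).
$$
*If $ZB^{-1/6}\ll m\ll Q$, then $(\mathsf E_{Z-m}-\mathsf E_Z)/m=(1+o(1))\,\mathsf I$.*

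## 5. Negatively charged systems

Let $B\ge Z^2$ and $B/Z^3\to0$. By Theorem 4.2, the energy still decreases between $Z+(1-\delta)Q$ and $Z+Q$, for each fixed $\delta>0$. Hence $N_{\max}\ge Z+(1-o(1))Q$.

For the upper bound, suppose that $\mathsf E_N<\mathsf E_{N-1}$, so that a ground state exists. Seiringer [S, Theorem 2] proved that then
$$
N<2Z+1+CZ^{1/3}+CZ(B/Z^3)^{2/5}.
$$
So Proposition 4.1 applies. We may assume that $N>Z+(1+\delta)Q$. By Theorem 3.5(iii), $\nu=0$ and $\int\rho=Z+Q+o(Q)$. Put $P=N-\int\rho$.

Let $0\le\theta\le1$ be a smooth cutoff that vanishes for $r\le8\bar r$ and equals $1$ for $r\ge16\bar r$. Following [L2], test the eigenvalue equation with $\theta(x_j)^2|x_j|$ times the ground state. (First use the weight $|x|/(1+\epsilon|x|)$, and then let $\epsilon\to0$.) Since $H_A\ge0$ and $\mathbf H_{N-1}\ge\mathsf E_N$, we get
$$
\Bigl\langle\sum_j\theta(x_j)^2\Bigl(\sum_{k\ne j}\frac{|x_j|}{|x_j-x_k|}-Z\Bigr)\Bigr\rangle\le\frac C{\bar r}\,\langle n'\rangle,\tag{5.1}
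$$
where $n'$ is the number of electrons with $r\ge8\bar r$.

Let $0\le\chi\le1$ be a smooth cutoff equal to $1$ for $r\le4\bar r$ and to $0$ for $r\ge5\bar r$. For $x_j\in\operatorname{supp}\theta$, Newton's theorem gives
$$
\sum_{k\ne j}|x_j-x_k|^{-1}\ge\int\frac{\chi(\xi)\varrho(\xi)}{|x_j-\xi|}\,d\xi.
$$
We replace $\varrho$ by $\rho$, using the inequality $|\int f(\varrho-\rho)|\lesssim\|\nabla f\|X^{1/2}$. By Theorem 3.5(ii), the inner bracket in (5.1) is then at least $cQ-\Xi$, where
$$
\Xi=C(\bar rX)^{1/2}+o(Q).
$$
The same inequality, applied to cutoff functions, gives
$$
P-\Xi\le\sum_j\theta(x_j)^2\le n'\le P+\Xi.
$$
Thus (5.1) implies
$$
\bigl\langle cQ(P-\Xi)-\Xi(P+\Xi)\bigr\rangle\le C\bar r^{-1}\langle P+\Xi\rangle.
$$
By Proposition 4.1 and (4.4), $\langle\Xi^2\rangle=o(Q^2)$. Also $Q\bar r\asymp R^2\to\infty$. Hence $P=o(Q)$, which contradicts our assumption on $N$. We have proved:

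**Theorem 5.1.** *If $B\ge Z^2$ and $B/Z^3\to0$, then*
$$
N_{\max}=Z+(1+o(1))\,\kappa\,\bar r\,(B/2\pi)^{2/3}.
$$

## 6. Free nuclei model

### 6.1. Preliminary arguments

Let $Z^2\le B\le\epsilon Z^3$ and $2Z-\epsilon Q\le N\le2Z$, with $\epsilon$ small. Let $\mathcal E$ denote the atomic density matrix energy. Let $\widehat{\mathcal E}(a)$ denote the molecular one for $N$ electrons, including the repulsion of the nuclei.

Proposition 4.1, convexity and (4.5) give $\Sigma_N=2\mathcal E(N/2)+O(ZB^{1/2})$. Therefore
$$
\widehat{\mathsf E}_N(a)-\Sigma_N=\widehat{\mathcal E}(a)-2\mathcal E(N/2)+O(B).\tag{6.1}
$$
We now use the units of Section 2, in which this error is $O(1)$. Let $\Gamma,\rho,\phi,\nu$ belong to the atom with $N/2$ electrons.

### 6.2. Binding

If $|a'|>4R$, then $\Gamma$ and its translate by $a$ occupy disjoint sets of field lines, by Theorem 3.5(ii). Their sum is therefore admissible. With $\mu=\zeta\delta_0-\rho$,
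$$
\widehat{\mathcal E}(a)-2\mathcal E(N/2)\le\mathsf D\bigl(\mu,\mu(\cdot-a)\bigr).
$$

The charge outside $r=3R$ is exponentially small. By Green's formula, the interaction of charges in two disjoint balls depends continuously on their exterior potentials. Let $a=Ra_0$, where $a_0$ is fixed and $|a_0'|>8$. Theorem 3.5 and (4.5) show that the right side equals
$$
R\,\bigl(\mathcal J(a_0)+O(\epsilon)+o(1)\bigr)\qquad\text{as }R\to\infty.
$$
Here $\mathcal J(a_0)$ is the interaction of two charge distributions, each with exterior potential $\mathcal H_{-\kappa}+\kappa$.

This potential is even, axially symmetric, and has no monopole term. Its leading term is $q_2P_2(\cos\alpha)r^{-3}$, where $P_l$ are the Legendre polynomials and
$$
q_2=-\tfrac52\kappa_0\int_{-1}^1|t|^{4/3}P_2(t)\,dt=-\tfrac{60}{91}\kappa_0\ne0.
$$
Since $P_2(\cos\alpha)r^{-3}=\frac12\partial_z^2r^{-1}$, we have
$$
\mathcal J(a_0)=6q_2^2\,P_4(\cos\alpha_0)\,|a_0|^{-5}+O(|a_0|^{-7}),
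$$
where $\alpha_0$ is the angle between $a_0$ and the field. For $\alpha_0=\pi/4$ we have $P_4=-13/32$. Fix $|a_0|$ large, and then take $\epsilon$ small. We obtain
$$
\inf_a\widehat{\mathcal E}(a)-2\mathcal E(N/2)\le-cR.\tag{6.2}
$$

### 6.3. Minimal distance

Put $\delta=(2R-|a|)_+$. We claim that, for every $a$,
$$
\widehat{\mathcal E}(a)-2\mathcal E(N/2)\ge cR\delta^8-CR\log R.\tag{6.3}
$$

The kinetic energy is at least $c\int\rho^3$. By scaling, the molecular energy without the nuclear repulsion is then at least $-CR^9$. Since $\zeta^2\asymp R^{10}$, this proves (6.3) for $|a|\le c_0R$, with $c_0$ small. So assume that $|a|\ge c_0R$.

Let $r_1=|x|$ and $r_2=|x-a|$. Let $\phi_j$ and $u_j=\phi_j+\nu$ be the atomic potentials centered at the two nuclei. Put
$$
b=1+(r_1+r_2-2R)_+,\qquad\mathcal T=\{|r_1-r_2|\le b/2\}.
$$
Define $\vartheta=0$ where $r_1-r_2\le-b/2$, and $\vartheta=\pi/2$ where $r_1-r_2\ge b/2$. In $\mathcal T$, interpolate linearly in $(r_1-r_2)/b$. Then $|\nabla\vartheta|\lesssim1/b$, and $\mathcal T$ contains neither nucleus.

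We apply (1.2) with $\psi=V-\tilde\phi$, where
$$
\tilde\phi=\cos^2\vartheta\,\phi_1+\sin^2\vartheta\,\phi_2.
$$
Let $\tilde\rho$ be the density associated with $\tilde u=\tilde\phi+\nu$. The IMS formula on each field line gives
$$
T(\tilde u)\le T(u_1)+T(u_2)+\int|\partial_z\vartheta|^2\tilde\rho.
$$
Put $\psi_j=\zeta/r_j-\phi_j$. Since $\tilde\phi=\phi_j$ near the $j$-th nucleus, Green's formula gives
$$
\|\nabla\psi\|^2-\|\nabla\psi_1\|^2-\|\nabla\psi_2\|^2-\frac{8\pi\zeta^2}{|a|}=\int\bigl(|\nabla\tilde\phi|^2-|\nabla\phi_1|^2-|\nabla\phi_2|^2\bigr).
$$
In $\mathcal T$, the Cauchy–Schwarz inequality bounds the last integrand by $2|\nabla\vartheta|^2(\phi_1-\phi_2)^2$. Outside $\mathcal T$, it equals $-|\nabla\phi_2|^2$ or $-|\nabla\phi_1|^2$. Equality in (1.2) for the two atoms now yields
$$
\widehat{\mathcal E}(a)-2\mathcal E(N/2)\ge\frac1{8\pi}\int_{\vartheta=\pi/2}|\nabla u_1|^2-C\int_{\mathcal T}\frac{\tilde\rho+(\phi_1-\phi_2)^2}{b^2}.\tag{6.4}
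$$

We estimate the last integral in three zones. We use Proposition 2.1, Lemma A.1 and the bipolar volume element $2\pi|a|^{-1}r_1r_2\,dr_1dr_2$.

(a) The part of $\mathcal T$ with $r_1+r_2\le2R$ has volume $O(R\delta)$. There $\tilde\rho\lesssim1+\delta^2$ and $|\phi_1-\phi_2|\lesssim1+\delta^3$. It contributes $O(R(1+\delta^7))$.

(b) In the rest of $\mathcal T$ we have $r_j-R\ge b/4-1/2$, so $\tilde\rho\lesssim1/b$ and $|\phi_j|\lesssim1$. For $1\le t\le R$, the part with $b\asymp t$ has volume $O(Rt^2)$. Summing over dyadic $t$ gives $O(R\log R)$.

(c) For $t\ge R$, the part with $b\asymp t$ has volume $O(t^3)$. By Theorem 3.5, $|\phi_j|\lesssim R/t$ there, and $\tilde\rho$ vanishes outside two cylinders of radius $2R$. Summing over dyadic $t$ gives $O(R)$.

Finally, let $\delta$ be large. Consider the rays from the first nucleus that make an angle at most $\frac12(\delta/R)^{1/2}$ with $a$. On their segments $R-\delta/8\le r_1\le R$, the law of cosines gives $r_1^2-r_2^2\ge|a|\delta/2$. Hence $b=1$ and $\vartheta=\pi/2$ on these segments.

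By Proposition 2.1, $u_1$ changes by at least $c\delta^4$ along each segment. The segments sweep out a cross-section of area $\asymp R\delta$. So the first term in (6.4) is at least $cR\delta^8$. This proves (6.3).

Combining (6.1), (6.2) and (6.3), and restoring the units, we obtain our main result.

**Theorem 6.1.** *There are constants $\epsilon,c,C>0$ with the following property. Let $Z^2\le B\le\epsilon Z^3$ and $2Z-\epsilon Q\le N\le2Z$.*

*(i) The molecule is bound, and*
$$
c\,Z^{1/5}B^{14/15}\le\mathcal D_N\le C\,Z^{1/5}B^{14/15}\log(Z^3/B).
$$
*In particular, there are bound molecular ions with positive charge of order $Z^{1/5}B^{4/15}$.*

*(ii) If $\widehat{\mathsf E}_N(a)\le\Sigma_N$, then*
$$
|a|\ge2\bar r-CB^{-1/3}\bigl(\log(Z^3/B)\bigr)^{1/8}.
$$

## Appendix A. One-dimensional estimates

Let $H=-\partial_z^2-u$, where $u$ is real and bounded, on the line or on an interval with Dirichlet conditions. Let $\rho$ be the density of an operator $\gamma$ with $1_{H<0}\le\gamma\le1_{H\le0}$.

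### A.1. Rough estimates

In this subsection the negative spectrum is discrete. Thus $\rho=\sum n_j|\psi_j|^2$, with $H\psi_j=\lambda_j\psi_j$, $\lambda_j\le0$ and $0\le n_j\le1$. Integration by parts gives
$$
\sum_jn_j\bigl(\|(\chi\psi_j)'\|^2+|\lambda_j|\,\|\chi\psi_j\|^2\bigr)=\int(u\chi^2+\chi'^2)\rho.\tag{A.1}
$$

**Lemma A.1.** *(i) If $u\le k^2$ on $(z-L,z+L)$, then $\rho(z)\lesssim k+L^{-1}$.*

*(ii) If $u\le-k^2$ there, then $\rho(z)\lesssim L^{-1}e^{-ckL}$.*

*Proof.* (i) After decreasing $L$ and rescaling, we may assume that $z=0$, $L=1$ and $u\le1$. Put $n(t)=\int_{-t}^t\rho$. The Lieb–Thirring inequality [LT] gives
$$
\int(\chi^2\rho)^3\lesssim\sum_jn_j\|(\chi\psi_j)'\|^2.
$$
By (A.1), $n(t)^3\lesssim(t'-t)^{-2}n(t')$ for $t<t'\le1$. Iterating along $t_j=1-2^{-j}$ gives $n(1/2)\lesssim1$. Sobolev's inequality and (A.1) then give $\rho(0)\lesssim n(1/2)$.

(ii) Here $\rho''\ge2k^2\rho$. Use (i) at $z\pm L/2$, and compare with a hyperbolic cosine. ∎

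### A.2. Reflection coefficients

Let $\operatorname{Im}\lambda=\tau>0$. Let $f_\pm$ be the solutions of $Hf=\lambda f$ that are square integrable at $\pm\infty$, or that satisfy the boundary condition at the corresponding end. Put $m_\pm=\mp f_\pm'/f_\pm$. The diagonal Green function is $G=(m_-+m_+)^{-1}$, and
$$
\bigl(\operatorname{Im}\bar ff'\bigr)'=-\tau|f|^2,\qquad\operatorname{Im}m_\pm\le0,\qquad|G|\le|\operatorname{Im}m_\pm|^{-1}.\tag{A.2}
$$
Unless stated otherwise, $\lambda=i\tau$. A real part of $\lambda$ can be absorbed in $u$. We write $G_0=\frac12(-u(z)-i\tau)^{-1/2}$, always taking square roots with positive real part.

Given a function $\tilde u\ge0$ of class $C^2$, put
$$
q=(-\tilde u-i\tau)^{1/2},\qquad p=-\frac{q'}{2q},\qquad\varepsilon=\tilde u-u-p'-p^2.
$$
Then $\operatorname{Im}q\le-|q|/\sqrt2$ and $\operatorname{Re}q\asymp\tau/|q|$. Define $w_\pm$ by $m_\pm=\mp p+q\,\frac{1-w_\pm}{1+w_\pm}$. Then
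$$
G=\frac{(1+w_-)(1+w_+)}{2q\,(1-w_-w_+)}.\tag{A.3}
$$

**Lemma A.2.** *On an interval where $|p|\le|q|/10$, we have $|1+w_\pm|\le4$ and*
$$
\mp w_\pm'=-2qw_\pm-\frac\varepsilon{2q}(1+w_\pm)^2.
$$
*Consequently, for $z_0<z$,*
$$
\Bigl|w_-(z)-w_-(z_0)e^{-2\int_{z_0}^zq}\Bigr|\le8\int_{z_0}^z\frac{|\varepsilon|}{|q|}\,e^{-2\int_t^z\operatorname{Re}q}\,dt.
$$
*The right side is at most $C\min\bigl(\int_{z_0}^z|\varepsilon/q|,\ \tau^{-1}\sup|\varepsilon|\bigr)$. The mirror-image statement holds for $w_+$.*

*Proof.* We have $1+w_\pm=2q/(q+m_\pm\pm p)$, and $\operatorname{Im}m_\pm\le0$ gives the first bound. The equation is obtained by substitution into $\mp m_\pm'=-u-i\tau-m_\pm^2$. Integrate it, and use $|q|^{-1}\lesssim\tau^{-1}\operatorname{Re}q$ for the last bound. ∎

We call $u$ *$(k,L)$-regular* at $z$ if, on an interval of length $\asymp L$ centered at $z$,
$$
u\asymp k^2,\qquad|u'|\lesssim k^2/L,\qquad|u'(t)-u'(t')|\lesssim k^2L^{-7/4}|t-t'|^{3/4}.
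$$
Suppose that $h=1/(kL)$ is small. Mollifying $u$ at the scale $1/k$ with an even kernel gives $\tilde u$ with
$$
|p|\lesssim1/L,\qquad|\tilde u-u|+|\varepsilon|\lesssim k^2h^{7/4}.\tag{A.4}
$$

### A.3. Estimates of the spectral function

**Lemma A.3.** *For every $\tau_0>0$,*
$$
\Bigl|\rho-\frac{\sqrt{u_+}}\pi+\frac1\pi\int_{\tau_0}^\infty\operatorname{Re}(G-G_0)\,d\tau+\frac{\tau_0}\pi\operatorname{Re}G(i\tau_0)\Bigr|\lesssim\tau_0\bigl(\operatorname{Im}G(i\tau_0)+|G_0(i\tau_0)|\bigr).\tag{A.5}
$$
*Suppose that $u_n\to u$ uniformly near $z$, that $G_n(i\tau)\to G(i\tau)$ for each $\tau>0$, and that $G$ is bounded as $\tau\to0$. Then $\rho_n(z)$ converges to the right side of (3.4). The same holds if all quantities are averaged over a parameter.*

*Proof.* Write $G=\int(E-\lambda)^{-1}d\sigma(E)$. By the resolvent identity, $G-G_0=O(|\lambda|^{-3/2})$ as $|\lambda|\to\infty$ with $\operatorname{Re}\lambda\le0$. Cauchy's theorem therefore gives (3.4) for the quantity $\sigma((-\infty,0))+\frac12\sigma(\{0\})$.

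Next, $\int_0^{\tau_0}E(E^2+\tau^2)^{-1}d\tau=\arctan(\tau_0/E)$, and
$$
\Bigl|\arctan\frac{\tau_0}E-\frac{\tau_0E}{E^2+\tau_0^2}\Bigr|\lesssim\frac{\tau_0^2}{E^2+\tau_0^2}.
$$
Integrating against $\sigma$ proves (A.5). An atom of $\sigma$ at $0$ is also covered by its right side.

For the convergence statement, Lemma A.2 with $\tilde u=0$ gives $G_n-G_0=O(\tau^{-3/2})$ for large $\tau$, uniformly in $n$. For $\tau$ in a compact subset of $(0,\infty)$, (A.2) bounds $G_n$ uniformly. Let $n\to\infty$ in (A.5), and then $\tau_0\to0$. Both sides of (A.5) involve $G$ through real linear expressions, so the inequality may be averaged first. ∎

**Lemma A.4.** *If $u$ is $(k,L)$-regular at $z$, then*
$$
|\rho(z)-\sqrt{u(z)}/\pi|\lesssim(k/L^2)^{1/3}+L^{-1}.
$$
*When $kL\lesssim1$, we assume here that the negative spectrum is discrete.*

*Proof.* If $kL\lesssim1$, use Lemma A.1. Otherwise take $\tau_0=k^2h^{2/3}$. For $\tau\ge\tau_0$, Lemma A.2 and (A.4) give
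$$
|w_\pm(z)|\lesssim e^{-c\tau L/|q|}+k^2h^{7/4}/\tau\ll1.
$$
By (A.3), $|G(i\tau_0)|\lesssim1/k$ and $\int_{\tau_0}^\infty|G-G_0|\,d\tau\lesssim kh$. So (A.5) gives an error $O(kh^{2/3})$, as claimed. ∎

## Comments

Lieb, Solovej and Yngvason [LSY1, LSY2] found the leading energy of heavy atoms for all field strengths. Their work shows that binding energies are of lower order when $B\ll Z^3$, and that binding is strong when $B\gg Z^3$. The transition between these regimes is discussed in [JY]. We know of no earlier lower bound on the binding energy of heavy atoms for $B\ll Z^3$. By (6.2), density matrix theory binds at every sufficiently small value of $B/Z^3$, so there is no threshold below which binding stops.

In our range, [I] gives the following:

- an atomic energy remainder $O(Z^{3/5}B^{4/5})$;
- an excess charge $O(Z^{2/5}B^{1/5})$;
- an ionization energy $O(Z^{4/15}B^{26/45})$;
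- a distance at least $(2-o(1))\bar r$ between the nuclei.

It poses the estimation of the overlap of the atoms as a problem. The dissociation energy, excess charge, ionization energy and overlap obtained here are each smaller than the corresponding bound by a power of $B/Z^3$. Earlier comparisons between density matrix theory and quantum mechanics are in [LSY1, HS]. For $B=0$, uniform bounds on the excess charge and asymptotics of many-electron ionization energies are given in the preprints [O1, O2], which we do not use.

Several ingredients are borrowed:

- Comparison of screened potentials with Thomas–Fermi barriers is central in [So].
- Lemma A.3 is a form of Pleijel's inequality [P].
- Section 4 uses Onsager's smearing argument and the lowest-band construction of [LSY1].
- Section 5 follows the strategy of [L2, SSS, I].
- The surface dipole layer is familiar from the theory of metals [LK].
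- Binding of neutral systems through multipoles occurs in Hartree-type theories [CL], and quadrupole forces between magnetized atoms are discussed in physics; see [La].

We have not removed the logarithm in Theorem 6.1 or computed $\kappa_0$. Theorem 4.2 concerns averaged ionization energies, not the removal of a single electron. The range $B<Z^2$ is not covered.
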